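\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\stab}{\mathfrak l}
\newcommand{\DD}{\mathcal D}
\newcommand{\MM}{\mathcal M}
\newcommand{\Sch}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\title{Diffeomorphism Groups Have Property (T)\\ in More Than One Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be the identity component of the diffeomorphism group of a closed
connected $N$-dimensional manifold. $G$ has Kazhdan's property (T) if and
only if $N\geq2$, and then it has a finite Kazhdan set. Moreover, for $N\geq2$
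every isometric action of $G$ on a UMD Banach space has a fixed point, whether
the action is continuous or not. This covers Hilbert spaces, and $L^p$ spaces
and Schatten classes with $1<p<\infty$. For continuous actions, the same holds
when gauge transformations are adjoined. It follows that a polarization of a
unitary representation of $G$ which is invariant modulo a Schatten class can
be made exactly invariant. Thus the fermionic construction of the Virasoro
representations has no analogue in higher dimensions, for any unitary
one-particle representation.
\end{abstract}

\section{Introduction}

To quantize a unitary representation of a group, one chooses a polarization,
i.e.\ a projection $\Pi$ which separates creation from annihilation operators.
The group acts projectively on the fermionic Fock space if it changes $\Pi$
only by Hilbert-Schmidt operators. It then acts by isometries on the affine
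Hilbert space of Hilbert-Schmidt perturbations of $\Pi$, and normal ordering
produces something new only if this action has no fixed point. This happens
for diffeomorphisms of the circle, and leads to the Virasoro algebra
\cite{PS86,Seg81}.

Larsson \cite{Lar00} started from the observation that normal ordering of
tensor fields diverges in $N>1$ dimensions. He quantized trajectories in a
finite jet space instead, at the price of a non-central extension. One may
ask whether the difficulty lies in the choice of fields and regularization, or
in the group itself. For gauge groups there are ways around it. The energy
representation \cite{GGV80} comes from an isometric action without fixed points
in every dimension, and Mickelsson and Rajeev \cite{MR88} obtained non-trivial
polarizations by replacing the Hilbert-Schmidt class with a larger Schatten
class.

We prove that for diffeomorphisms the difficulty lies in the group. Let $G$ be
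the identity component of the diffeomorphism group of a closed connected
manifold of dimension $N\geq2$. Then every isometric action of $G$ on a Hilbert
space, a reflexive Schatten class, or any other UMD space has a fixed point. No
continuity is assumed. For continuous actions, the distance from a point to the
fixed set is controlled by its displacement under finitely many
diffeomorphisms. In particular $G$ has Kazhdan's property (T): the trivial
representation is isolated among all continuous unitary representations.

The proof has three steps. First we embed $\RR^2$ in $G$ as a group of shears
of an annulus, in such a way that linear maps of $\RR^2$ are induced by
conjugation. This forces $\RR^2$ to have a fixed point. Next, a shear moves
compact sets off to the edge of its support, and this allows us to combine the
fixed points of different groups of shears. The result is a point fixed by all
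diffeomorphisms supported in a ball. Finally, a point which is fixed on both
sides of a hypersurface is fixed across it, so that balls can be glued together.

Property (T) was introduced by Kazhdan \cite{Kaz67}, and our first step is a
Banach space version of his argument for $SL(2,\RR)\ltimes\RR^2$; see also
\cite{BHV08}. Known infinite-dimensional Kazhdan groups include groups of
continuous maps into $SL(n)$, $n\geq3$ \cite{Cor06,Sha99}, the unitary group
\cite{Bek03}, and all Roelcke precompact Polish groups \cite{Iba21}. Fixed point
theorems for higher rank Lie groups and their lattices are due to Bader, Furman,
Gelander and Monod for $L^p$ spaces \cite{BFGM07}, and to Oppenheim \cite{Opp23}
and de Laat and de la Salle \cite{LS23} for uniformly convex spaces. For
diffeomorphism groups, the only earlier result on property (T) known to us is its
failure for the circle, which was exploited by Navas \cite{Nav02}. The closest
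no-go theorem in higher dimensions is that of Janssens and Niestijl \cite{JN25},
which assumes a positive energy condition. No such condition is used here.

The fixed point theorem for continuous actions extends to the automorphism group
of a principal bundle, with any structure group. The reason is that, for
$N\geq2$, invariance under diffeomorphisms implies invariance under gauge
transformations.

\section{Groups and Actions}

Let $M$ be a closed connected smooth manifold of dimension $N$. Unless otherwise
stated, $N\geq2$. For any manifold $U$, let $G(U)$ be the group of smooth
diffeomorphisms which are joined to the identity by a compactly supported
isotopy. We write $G=G(M)$. If $U$ is open in $V$, then $G(U)\subset G(V)$.

Banach spaces are real, so their surjective isometries are affine. An isometric
action of $G(U)$ on a Banach space $E$ is {\em continuous} if $g_nv\to gv$ for all
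$v\in E$, whenever $g_n\to g$ in the $C^\infty$ topology with supports in a
common compact set. $\Fix(A)$ is the set of fixed points of a subgroup $A$.
For a finite set $S$ of group elements, put
\begin{equation}
\delta_S(v)=\max_{s\in S}\|sv-v\|.
\end{equation}

We assume throughout that $E$ is a UMD space, i.e.\ that martingale differences
in $E$ are unconditional. Examples are Hilbert spaces, the spaces $L^p$ and the
Schatten classes $\Sch_p$ for $1<p<\infty$, and their closed subspaces. Two
properties of UMD spaces will be used; see \cite[Chaps.~4, 5]{HNVW16} and
\cite[Sect.~2]{BFGM07}.

First, $E$ is superreflexive, so it has an equivalent uniformly convex norm
$|\cdot|$. If $\pi$ is the linear part of an isometric action, then
$\sup_g|\pi(g)v|$ is an equivalent, invariant and uniformly convex norm, with
bounds independent of the action. Hence we may and do assume that $E$ is
uniformly convex. Constants said to depend on $E$ depend only on its modulus of
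convexity and its UMD constant.

Second, Mikhlin's theorem holds in $E$. For a real even function $\omega$ on
$\RR^2$, let $\|\omega\|_\MM$ be its norm as a Fourier multiplier on
$L^2(\RR^2;E)$. Then
\begin{equation}\label{mikhlin}
\|\omega\|_\MM<\infty\quad
\text{if $\omega$ is smooth on $\RR^2\setminus\{0\}$ and homogeneous of degree zero.}
\end{equation}
A change of variables gives $\|\omega\circ\gamma\|_\MM=\|\omega\|_\MM$ for
$\gamma\in GL(2,\RR)$.

A subgroup $A$ will be called {\em rigid in} $G(U)$ if there is a finite set
$S\subset G(U)$ with the following property. For each $E$ there is a constant $C$
such that, in every continuous isometric action of $G(U)$ on $E$, the set
$\Fix(A)$ is non-empty and
\begin{equation}\label{rigid}
\dist(v,\Fix(A))\leq C\,\delta_S(v),\qquad v\in E.
\end{equation}
Rigidity passes to subgroups of $A$, and is preserved by diffeomorphisms and by
open embeddings of $U$. Estimates of the form (\ref{rigid}) can be applied in
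succession, because
\begin{equation}\label{succ}
\delta_S(v')\leq\delta_S(v)+2\|v-v'\|.
\end{equation}

\section{Preliminaries}

Given a continuous action of $G(U)$ and a point $v$, let $\stab_v$ be the set of
compactly supported vector fields $\xi$ such that $\exp(t\xi)v=v$ for all
$t\in\RR$.

\begin{lemma}\label{lie}
\begin{itemize}
\item[i.] $\stab_v$ is a Lie algebra, closed under $C^\infty$ limits with
supports in a common compact set.
\item[ii.] For $V$ open in $U$, $G(V)$ fixes $v$ if and only if $\stab_v$
contains all vector fields with compact support in $V$.
\item[iii.] If each $G(V_\alpha)$ fixes $v$, then so does
$G(\bigcup_\alpha V_\alpha)$.
\end{itemize}
\end{lemma}

\begin{proof}
$\stab_v$ is closed because flows depend continuously on their generators. It is
a vector space because $(\exp(\xi/n)\exp(\eta/n))^n\to\exp(\xi+\eta)$ in the
$C^\infty$ topology. It is invariant under $\exp(t\xi)$ for $\xi\in\stab_v$, and
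differentiation in $t$ shows that it is closed under brackets. A compactly
supported isotopy is a $C^\infty$ limit of piecewise autonomous ones, which gives
ii. Then iii follows by a partition of unity.
\end{proof}

By uniform convexity, a non-empty bounded set $O\subset E$ lies in a unique closed
ball of minimal radius. We speak of the {\em centre} and the {\em radius} of $O$.
An isometry which maps $O$ onto itself fixes the centre. If $\Fix(A)$ is
non-empty, the orbit $Av$ has radius at most $\dist(v,\Fix(A))$. Its centre $v'$
therefore satisfies
\begin{equation}\label{centre}
v'\in\Fix(A),\qquad \|v'-v\|\leq\dist(v,\Fix(A)).
\end{equation}

\begin{lemma}\label{nested}
Let $\tau$ be a surjective isometry of $E$, and let $O_k$, $k\in\ZZ$, be non-empty
bounded sets with $\tau O_k=O_{k+1}\subset O_k$. Then all the $O_k$ and their union
have the same centre. This centre is fixed by every surjective isometry which maps
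some $O_k$ into some $O_l$.
\end{lemma}

\begin{proof}
If $O\subset O'$ have the same radius, the minimal ball of $O'$ is also that of
$O$. The $O_k$ are nested and have equal radii, so they have a common minimal
ball, and it contains their union. If $gO_k\subset O_l$, the same remark shows that
$gO_k$ has this minimal ball too.
\end{proof}

The next lemma is a standard property of superreflexive spaces \cite{Jam72}.

\begin{lemma}\label{james}
For each $\eps>0$ there is an integer $L$, depending on $\eps$ and $E$, with the
following property. If $z_1,\dots,z_L\in E$ have norm at most $R$, then for some
$k<L$ a convex combination of $z_1,\dots,z_k$ is within $\eps R$ of a convex
combination of $z_{k+1},\dots,z_L$.
\end{lemma}

\begin{proof}
Let $R=1$ and $L=2^m$, and suppose that the conclusion fails. Then the averages of
the $z_l$ over two adjacent blocks of indices are more than $\eps$ apart. Let
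$\kappa>0$ be the modulus of convexity at $\eps$. By induction, the average over a
block of length $2^i$ has norm at most $(1-\kappa)^i$. For the two halves this gives
$\eps<2(1-\kappa)^{m-1}$, which is false for large $m$.
\end{proof}

\section{Translations of the Plane}

Let $\gamma_0$ be twice the identity matrix, let
$\gamma_1=\operatorname{diag}(1/8,8)$, and let $\gamma_2$ be the conjugate of
$\gamma_1$ by the rotation through $\pi/4$. These matrices are symmetric and
positive.

\begin{lemma}\label{plane}
Let $a\mapsto T_a$ be a continuous isometric action of $\RR^2$ on $E$. Suppose that
$S=\{\hat\gamma_0,\hat\gamma_1,\hat\gamma_2\}$ consists of surjective isometries with
\begin{equation}\label{conj}
\hat\gamma\,T_a\,\hat\gamma^{-1}=T_{\gamma^{-1}a},\qquad
\gamma=\gamma_0,\gamma_1,\gamma_2.
\end{equation}
Then each $v\in E$ is within $C\delta_S(v)$ of a point fixed by all $T_a$, where $C$
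depends only on $E$.
\end{lemma}

\begin{proof}
Put $\delta=\delta_S(v)$. The symbol $\lesssim$ denotes an inequality up to a
constant which depends only on $E$. By (\ref{conj}) for $\gamma_0$, we have
$\|T_av-v\|\leq\|T_{a/2}v-v\|+2\delta$, so that
\begin{equation}\label{log}
\|T_av-v\|=O(\log|a|),\qquad |a|\to\infty.
\end{equation}
For real even $\sigma\in C_c^\infty(\RR^2)$, define
\[
\sigma[v]=\int\check\sigma(a)\,T_av\,da,
\]
where $\check\sigma$ is the convolution kernel of the multiplier $\sigma$, so
$\int\check\sigma=\sigma(0)$. Fix such a function $\phi$, with $\phi(p)=1$ for
$|p|\leq1$ and $\phi(p)=0$ for $|p|\geq2$. Put $\phi_j(p)=\phi(2^jp)$ and
$v_j=\phi_j[v]$. Then $v_j\to v$ as $j\to-\infty$.

Let $\DD$ consist of those $\sigma$ which vanish near the origin. For
$\sigma\in\DD$, and $\omega$ real, even and smooth away from the origin,
\begin{align}
\|\sigma[v]-\sigma[v']\|&\leq\|\sigma\|_\MM\,\|v-v'\|,\label{lip}\\
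\|(\omega\sigma)[v]\|&\lesssim\|\omega\|_\MM\,\|\sigma[v]\|,\label{mult}\\
\|(\sigma\circ\gamma^k)[v]\|&=\|\sigma[\hat\gamma^kv]\|.\label{equiv}
\end{align}
To see this, let $\pi$ be the linear part of $T$, and
$\pi(\sigma)=\int\check\sigma(a)\pi(a)\,da$. The transference principle
\cite{BGM89,CW77} states that $\|\pi(\sigma)\|\leq\|\sigma\|_\MM$, which is
(\ref{lip}). If $\psi=\phi_i-\phi_j$ equals one on $\supp\sigma$, then
$(\omega\sigma)[v]=\pi(\omega\psi)\,\sigma[v]$, because $\check\sigma$ has mean zero.
Since $\|\psi\|_\MM\leq2\|\check\phi\|_{L^1}$, we obtain (\ref{mult}). Finally,
(\ref{equiv}) follows from (\ref{conj}) by a change of variables. The same change of
variables gives $v_{j+1}=\hat\gamma_0^{-1}\phi_j[\hat\gamma_0v]$, whence
\begin{equation}\label{slow}
\big|\,\|v_{j+1}-v\|-\|v_j-v\|\,\big|\lesssim\delta.
\end{equation}

We claim that $\sup_j\|v_j-v\|\leq C\delta$. Let $\eps>0$ be a small constant, to be
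fixed below. Take $L$ from Lemma \ref{james} and put $w=6L+2$. Suppose that
$\sup_j\|v_j-v\|>R>C\delta$, where $C$ is large compared with $Lw$. By (\ref{slow}),
there is an $n$ such that
\begin{equation}\label{window}
R/2\leq\|v_j-v\|\leq2R,\qquad n\leq j\leq n+Lw.
\end{equation}

We first find a radial cutoff which is almost invariant under $\gamma_1$ and
$\gamma_2$. Apply Lemma \ref{james} to $z_l=v_{n+lw}-v$. It yields $k<L$ and a
difference of convex combinations
\[
\eta=\sum_{l\leq k}\alpha_l\phi_{n+lw}-\sum_{l>k}\beta_l\phi_{n+lw}\in\DD,
\qquad\|\eta[v]\|\leq2\eps R.
\]
Put $j=n+kw+3L+1$. Then $\eta=1$ on the annulus
$2^{-j-3L}\leq|p|\leq2^{1-j+3L}$. For $\gamma=\gamma_1,\gamma_2$ and $1\leq l\leq L$,
the function $\phi_j\circ\gamma^l-\phi_j$ is supported in this annulus, and its
multiplier norm is at most $2\|\check\phi\|_{L^1}$. By (\ref{mult}),
$\|(\phi_j\circ\gamma^l-\phi_j)[v]\|\lesssim\eps R$. Moreover,
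$(\phi_i\circ\gamma^l)[v]\to v$ as $i\to-\infty$. For sufficiently negative $i$, the
function $\psi=\phi_i-\phi_j\in\DD$ therefore satisfies
\begin{equation}\label{psi}
R/4\leq\|\psi[v]\|\leq3R,\qquad
\|(\psi\circ\gamma^l-\psi)[v]\|\lesssim\eps R\quad(1\leq l\leq L).
\end{equation}

Next we decompose $\psi[v]$ into sectors. Let $r=|p_2/p_1|$. Fix smooth even
functions $\theta_1$ and $\omega$, homogeneous of degree zero, such that
$\theta_1=1$ for $1/3\leq r\leq3$, $\theta_1=0$ outside $1/4\leq r\leq4$,
$\omega=1$ for $r\leq4$, and $\omega=0$ for $r\geq8$. Write $\gamma=\gamma_1$. Since
$\gamma$ multiplies $r$ by $64$,
\begin{equation}\label{sectors}
(\theta_1\circ\gamma^k)(\omega\circ\gamma^l)=
\begin{cases}\theta_1\circ\gamma^k,&l\leq k,\\0,&l>k.\end{cases}
\end{equation}
The vectors $z_l=((\omega\circ\gamma^l)\psi)[v]$ have norm $\lesssim R$, by
(\ref{mikhlin}) and (\ref{mult}). Apply Lemma \ref{james} to them, and let $k$ be the
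resulting index. Multiplying the corresponding difference of convex combinations by
$\theta_1\circ\gamma^k$, and using (\ref{mult}) and (\ref{sectors}), we get
\[
\|((\theta_1\circ\gamma^k)\psi)[v]\|\lesssim\eps R.
\]
By (\ref{psi}) and (\ref{mult}), the same bound holds for
$((\theta_1\psi)\circ\gamma^k)[v]$. Since $\|\hat\gamma^kv-v\|\leq L\delta$,
(\ref{equiv}) and (\ref{lip}) give
\begin{equation}\label{piece}
\|(\theta_1\psi)[v]\|\lesssim\eps R+L\delta.
\end{equation}
After rotation through $\pi/4$, the function $\theta_2=1-\theta_1$ is supported in
$1/2\leq r\leq2$. The same argument with $\gamma_2$ therefore proves (\ref{piece}) for
$\theta_2$. Adding the two estimates, we find $R\leq c(\eps R+L\delta)$, with $c$
depending only on $E$. Now fix $\eps=1/(2c)$. Then $R\leq2cL\delta$, which is a
contradiction if $C\geq2cL$. This proves the claim.

For fixed $a$, (\ref{log}) implies that as $j\to+\infty$,
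\[
T_av_j-v_j=\int\big(\check\phi_j(b-a)-\check\phi_j(b)\big)(T_bv-v)\,db=O(j2^{-j}).
\]
Since $E$ is reflexive, the $v_j$ have a weak cluster point. It is fixed by every
$T_a$, and it is within $C\delta$ of $v$.
\end{proof}

\section{Shears}

Let $I\subset\RR$ be a bounded open interval, with coordinate $u$. Let $X$ be a smooth
vector field on $\RR$, positive on $I$ and zero elsewhere. There is a diffeomorphism
$y:I\to\RR$, unique up to an additive constant, such that $X=\partial_y$. We call $X$
{\em admissible} on $I$ if $Y=y\partial_y$, extended by zero, is also smooth on $\RR$.

Such fields exist by the flattening trick of Muller and Tsuboi \cite{Tsu84}. Take
$|y|=\exp\exp(1/d)$ near each end of $I$, where $d$ is the distance to that end. There
$Y=\pm d^2e^{-1/d}\partial_u$ and $X=Y/y$, and both vanish to infinite order. If $X$ is
admissible, $Z$ has compact support in $I$, and $X+Z>0$ on $I$, then $X+Z$ is also
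admissible, since its coordinate $y$ differs from that of $X$ by a constant near each
end.

For a manifold $B$ and $f,g\in C_c^\infty(B)$, define $s_f=\exp(fX)$ and
$m_g=\exp(gY)$ in $G(B\times\RR)$. They are the identity outside $B\times I$, and on
$B\times I$,
\begin{equation}\label{shear}
s_f(b,y)=(b,y+f(b)),\qquad m_g(b,y)=(b,e^{g(b)}y).
\end{equation}
We call $s_f$ a {\em shear}.

\begin{lemma}\label{shears}
Let $X$ be admissible and $\Omega\subset\RR^{N-1}$ bounded and open. The group
$\{s_f:f\in C_c^\infty(\Omega)\}$ is rigid in $G(\RR^N)$.
\end{lemma}

\begin{proof}
Let $B=S^1\times\RR^{N-2}$, with coordinates $(\theta,z)$, where $\theta$ is a unit
vector in $\RR^2$. A rectangle in the plane is a straight piece of an embedded annulus
$S^1\times\RR$. Hence we can regard $\Omega$ as a relatively compact open subset of
$B$, and embed $B\times\RR$ in $\RR^N$ by a map which is the identity on
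$\Omega\times I$. It suffices to prove rigidity in $G(B\times\RR)$.

Choose $\chi\in C_c^\infty(\RR^{N-2})$ with $\chi(z)=1$ on $\Omega$; for $N=2$ take
$\chi=1$. For $a\in\RR^2$, put
\[
f_a(\theta,z)=\chi(z)\langle a,\theta\rangle,\qquad T_a=s_{f_a}.
\]
Write $\gamma=e^\Lambda$, with $\Lambda$ symmetric, for each of
$\gamma_0,\gamma_1,\gamma_2$. The flow
\begin{equation}
(\theta,z,y)\longmapsto
\Big(\frac{e^{t\Lambda}\theta}{|e^{t\Lambda}\theta|},\ z,\
\frac{y}{|e^{t\Lambda}\theta|}\Big)
\end{equation}
on $B\times I$ is generated by the sum of a vector field on $S^1$ and
$-\langle\Lambda\theta,\theta\rangle Y$. This generator is smooth on $B\times\RR$. Its
flow preserves the compact set $S^1\times\supp\chi\times\bar I$, which contains the
supports of all the $T_a$. Cut the generator off outside this set, and let
$\hat\gamma\in G(B\times\RR)$ be the time one map. The identity
\[
\frac{y+\chi(z)\langle a,\theta\rangle}{|\gamma\theta|}
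=\frac{y}{|\gamma\theta|}
+\chi(z)\Big\langle\gamma^{-1}a,\frac{\gamma\theta}{|\gamma\theta|}\Big\rangle
\]
shows that (\ref{conj}) holds. By Lemma \ref{plane}, the group of the $T_a$ is rigid.

It remains to show that a point $v$ fixed by all $T_a$ is fixed by all $s_f$,
$f\in C_c^\infty(\Omega)$. This is an instance of the Mautner phenomenon. For
$g\in C_c^\infty(B)$, (\ref{shear}) gives
\begin{equation}
m_{g/t}\,T_{ta}\,m_{g/t}^{-1}\,T_{ta}^{-1}=s_{t(e^{g/t}-1)f_a}
\longrightarrow s_{gf_a},\qquad t\to\infty.
\end{equation}
The left side moves $v$ by at most $2\|m_{g/t}v-v\|$, which tends to zero. Hence
$s_{gf_a}$ fixes $v$. Every $f\in C_c^\infty(\Omega)$ is a sum of two functions
$gf_a$, namely
$f=\sum_{i=1}^2 f\langle e_i,\theta\rangle f_{e_i}$, where $e_1,e_2$ is the standard
basis.
\end{proof}

\section{Fixed Points}

Our main result is the following.

\begin{theorem}\label{main}
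Let $M$ be a closed connected manifold of dimension $N\geq2$. There is a finite set
$S\subset G$ such that, for every UMD space $E$ and every continuous isometric action
of $G$ on $E$, the set $\Fix(G)$ is non-empty and
\begin{equation}\label{mainest}
\dist(v,\Fix(G))\leq C\max_{s\in S}\|sv-v\|,\qquad v\in E.
\end{equation}
The size of $S$ depends only on $N$, and $C$ only on $N$ and $E$.
\end{theorem}

In a unitary representation without invariant vectors, $\Fix(G)=\{0\}$. Then
(\ref{mainest}) says that every unit vector is moved at least $1/C$ by some element of
$S$. Thus $G$ has property (T), and $S$ is a Kazhdan set. The same $S$ is a Kazhdan set
for the identity component of the group of $C^r$ diffeomorphisms, for each integer
$r\geq1$, because $G$ is dense in that group.

Some restriction on $E$ is necessary. The logarithms of the positive continuous
densities on $M$ form an affine space over $C(M)$. On this space $G$ acts
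continuously and isometrically, with unbounded orbits.

The proof requires three more lemmas. Let $Q=(0,1)^N$. Fix a field $\partial_y$ which
is admissible on $(0,1)$, and let $\tau\in G(\RR^N)$ be a corresponding shear in the
direction $x_1$, with coefficient one on $[0,1]^{N-1}$. On $Q$, $\tau$ sends $y(x_1)$
to $y(x_1)+1$ and leaves the other coordinates unchanged.

\begin{lemma}\label{combine}
Let $A_1,\dots,A_m$ be subgroups of $G(Q)$ which are normalized by $\tau$ and rigid in
$G(\RR^N)$. Then the group they generate is rigid in $G(\RR^N)$.
\end{lemma}

\begin{proof}
The cyclic group generated by $\tau$ is rigid by Lemma \ref{shears}. Given $v$, let
$v_0$ be the nearest point fixed by $\tau$, and let $v_l$ be the centre of the orbit
$A_lv_{l-1}$. By (\ref{centre}) and (\ref{succ}), $\|v_m-v\|\leq C\delta_S(v)$, where
$S$ is the union of the finite sets involved.

We show by induction that $v_l$ is fixed by $\tau$ and $A_1,\dots,A_l$. It is fixed by
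$A_l$ by construction. Let $A_l^k$ be the group of elements of $A_l$ supported in
$\{y(x_1)>k\}$, and put $O_k=A_l^kv_{l-1}$. Then $\tau O_k=O_{k+1}\subset O_k$. The
union of the $O_k$ is $A_lv_{l-1}$, because elements of $G(Q)$ have compact support in
$Q$. For the same reason, an element $g\in A_i$ with $i<l$ commutes with $A_l^k$ for
large $k$. Since $g$ fixes $v_{l-1}$, it preserves $O_k$. By Lemma \ref{nested}, both
$g$ and $\tau$ fix $v_l$.
\end{proof}

\begin{lemma}\label{local}
If $U\subset\RR^N$ is bounded and open, then $G(U)$ is rigid in $G(\RR^N)$.
\end{lemma}

\begin{proof}
For an open box $W$, let $F_i(W)$ be the group generated by the flows of the vector
fields $h\partial_i$, $h\in C_c^\infty(W)$. We first show that these groups are rigid.

Take open intervals $J$ and $I$ with $\bar J\subset I$ and $\bar I\subset(0,1)$, and
let $X$ be admissible on $I$. For $0\leq k\leq3$, let $Z_k$ be a vector field with
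compact support in $I$, equal to $u^k\partial_u$ near $\bar J$. Let
$Z_4=\rho\,\partial_u$, where $\rho$ is smooth, positive on $J$ and zero elsewhere.
For small $c>0$, the six fields $X$ and $X+cZ_k$ are admissible on $I$. For each of
them, consider the group of shears in the direction $u=x_N$ with coefficients in
$C_c^\infty(\Omega)$, where $\Omega=(0,1)^{N-1}$. These six groups lie in $G(Q)$. They
are normalized by $\tau$, because $x_1$ is a coordinate on $\Omega$. By Lemmas
\ref{shears} and \ref{combine}, the group they generate is rigid.

Let $v$ be fixed by this group. Let $\mathfrak m$ be the set of compactly supported
vector fields $Z$ on $I$ such that $fZ\in\stab_v$ for all $f\in C_c^\infty(\Omega)$.
By Lemma \ref{lie}, $\mathfrak m$ is a vector space containing $Z_0,\dots,Z_4$. It is a
Lie algebra, because $[fZ,f'Z']=f[Z,Z']$ when $f'=1$ on $\supp f$. A direct calculation
shows that, for $Z$ supported in $\bar J$,
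\begin{equation}
[Z_2,[Z_1,Z]]-[Z_3,[Z_0,Z]]-[Z_2,Z]=4uZ.
\end{equation}
Thus $\mathfrak m$ contains $q\rho\,\partial_u$ for every polynomial $q$. For
$h\in C_c^\infty(J)$, approximate $h/\rho$ by polynomials in $C^\infty(\bar J)$; it
follows that $h\partial_u\in\mathfrak m$. Products span a dense subspace of
$C_c^\infty(\Omega\times J)$, so $F_N(\Omega\times J)$ fixes $v$. Hence this group is
rigid. By an affine change of coordinates, so is every $F_i(W)$.

The groups $F_1(Q),\dots,F_N(Q)$ are normalized by $\tau$. By Lemma \ref{combine} they
generate a rigid group, and by Lemma \ref{lie} it has the same fixed points as $G(Q)$.
Finally, $U$ is contained in an affine image of $Q$.
\end{proof}

\begin{lemma}\label{across}
Consider a continuous isometric action of $G$. Let $V\subset M$ be open, and let
$\Sigma$ be a smoothly embedded hypersurface which is closed in $V$. A point $v$ fixed
by $G(V\setminus\Sigma)$ is fixed by $G(V)$.
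\end{lemma}

\begin{proof}
Around a point of $\Sigma$, take a chart $(-3,3)^N\subset V$ in which
$\Sigma=\{x_1=0\}$. By Lemma \ref{lie}, it suffices to show that $v$ is fixed by each
$g\in G(W)$, where $W=(-1,1)^N$.

Let $r_t$ be the flow of a vector field which has compact support in the chart and
equals $\partial_1$ on $[-2,2]^N$. Then $r_tv$ is fixed by $G(V\setminus r_t\Sigma)$.
For $0<t<1$, the hypersurface $r_t\Sigma$ meets $W$ in the set where $x_1=t$. Let
$h=\exp(-\lambda\partial_1)$, where $\lambda\geq0$ has compact support in the part
$x_1>0$ of the chart, and equals one on $[t/2,1]\times[-1,1]^{N-1}$. Then $h$ fixes
$v$, and $hW\subset W\cap\{x_1<t\}$. Hence $hgh^{-1}$ fixes $r_tv$, and
\begin{equation}
\|gv-v\|=\|hgh^{-1}v-v\|\leq2\|r_tv-v\|.
\end{equation}
The right side tends to zero with $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By means of a triangulation, cover $M$ by the interiors of $N+1$ finite families of
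disjoint smooth closed balls. The balls in one family can be shrunk and moved into a
chart by an ambient isotopy, so they lie in a single ball. Thus
$M=U_0\cup\dots\cup U_N$, where each $U_i$ is the open unit ball in some chart
$\RR^N\subset M$. By Lemma \ref{local}, each $G(U_i)$ is rigid in $G$, with a finite
set and a constant obtained from those for the unit ball in $\RR^N$. Let $S$ be the
union of these $N+1$ finite sets.

Put $v_{-1}=v$, and let $v_i$ be the centre of $G(U_i)v_{i-1}$. By (\ref{centre}) and
(\ref{succ}), $\|v_N-v\|\leq C\delta_S(v)$. Suppose inductively that $v_{i-1}$ is fixed
by $G(V)$, where $V=U_0\cup\dots\cup U_{i-1}$. The group $G(V\setminus\bar U_i)$ fixes
$v_{i-1}$ and commutes with $G(U_i)$. It therefore preserves the orbit $G(U_i)v_{i-1}$,
and fixes $v_i$. Since $G(U_i)$ also fixes $v_i$, so does
$G(V\setminus\partial U_i)$. By Lemma \ref{across}, $v_i$ is fixed by $G(V)$, and by
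Lemma \ref{lie} it is fixed by $G(V\cup U_i)$. Hence $v_N\in\Fix(G)$.
\end{proof}

The existence of a fixed point is in fact a property of $G$ as an abstract group.

\begin{theorem}\label{abstract}
For $N\geq2$, every isometric action of $G$ on a UMD space has a fixed point, whether
it is continuous or not.
\end{theorem}

\begin{proof}
Fix $v\in E$ and put $\ell(g)=\|gv-v\|$. We first show that $\ell$ is bounded near the
identity. This is known for all length functions \cite{Mil13}; we give a short proof
by the usual method of disjoint supports.

We need the smooth perfectness theorem of Haller, Rybicki and Teichmann
\cite[Props.~3 and 4]{HRT13}, in the following form. Let the open sets
$V_1,\dots,V_m$ cover $M$, and let $\mathcal W$ be a neighbourhood of the identity in
$G$. Then every $g$ close enough to the identity is a product of $6(N+1)m$ commutators
$[a,b]$, where $a,b\in\mathcal W$ are both supported in one $V_i$.

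It therefore suffices to prove the following: for a smooth closed ball $V$, there is a
$\mathcal W$ such that $\ell([a,b])$ is bounded for $a,b\in\mathcal W$ supported in
$V$. Choose disjoint open balls $D_1,D_2,\dots$ in a compact part of one chart. Choose
$h_k\in G(D_k)$, different from the identity and within $2^{-k-1}$ of it in the $C^k$
norm. Then $h_k$ moves some small ball in $D_k$ off itself. Let $\varphi_k\in G$ map
$V$ into this ball, and put $H_k=\prod_{j\neq k}h_j\in G$.

If no $\mathcal W$ works, there are $a_k,b_k$, supported in $V$ and as close to the
identity as we please, with
\[
\ell([a_k,b_k])\geq k+2\ell(\varphi_k)+4\ell(H_k).
\]
We can arrange that $a=\prod_k\varphi_ka_k\varphi_k^{-1}$ and
$b=\prod_k\varphi_kb_k\varphi_k^{-1}$ converge in $G$. Comparison of supports gives
\begin{equation}
[a,H_kbH_k^{-1}]=\varphi_k[a_k,b_k]\varphi_k^{-1}.
\end{equation}
Hence $k\leq2\ell(a)+2\ell(b)$ for all $k$, which is absurd.

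Now define
\[
r(z)=\inf_{\mathcal W}\sup_{g\in\mathcal W}\|gv-z\|,\qquad z\in E,
\]
where $\mathcal W$ runs over the neighbourhoods of the identity. This function is
finite and $1$-Lipschitz. Let $r_0$ be its infimum. The diameter of the set
$\{r\leq r_0+\eps\}$ tends to zero with $\eps$. For $r_0=0$ this follows from the
triangle inequality. For $r_0>0$ it follows from uniform convexity, since otherwise
some midpoint would have $r<r_0$. Thus $r$ has a unique minimum point $c$, the
asymptotic centre.

Given $\eps>0$, choose $\mathcal W$ such that $\|gv-c\|\leq r_0+\eps$ on $\mathcal W$,
and a neighbourhood $\mathcal W_1$ with
$\mathcal W_1^{-1}\mathcal W_1\subset\mathcal W$. Then $r(hc)\leq r_0+\eps$ for
$h\in\mathcal W_1$. Hence $hc\to c$ as $h$ tends to the identity. The points with
continuous orbit maps thus form a non-empty, closed, invariant affine subspace of $E$.
Theorem \ref{main} applies to the action on this subspace.
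\end{proof}

The metric of a tree is a squared Hilbert distance \cite[Sect.~2.3]{BHV08}, so every
action of $G$ on a tree has bounded orbits. By contrast, if $M$ is an orientable
surface of positive genus, $G$ acts with unbounded orbits on a Gromov hyperbolic graph
\cite{BHW22}.

\section{Gauge Groups}

Let $K$ be a finite-dimensional Lie group with Lie algebra $\mathfrak k$, and let
$P\to M$ be a principal $K$-bundle. For $U$ open in $M$, let $\hat G(U)$ be the group
of automorphisms of $P$ which are joined to the identity by an isotopy of
automorphisms, supported over a compact subset of $U$. The group $\hat G=\hat G(M)$ is
an extension of $G$ by a group of gauge transformations. We write $\hat G(\RR^N)$ for
the corresponding group of the trivial bundle. It contains $G(\RR^N)$, and the gauge
transformations $\exp(fZ)$, where $f\in C_c^\infty(\RR^N)$ and $Z\in\mathfrak k$.

Lemmas \ref{lie} and \ref{across} hold for these groups, with the same proofs. One uses
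$K$-invariant vector fields on $P$, and lifts $r_t$ and $h$ by a local trivialization.

\begin{theorem}\label{gauge}
Let $N\geq2$.
\begin{itemize}
\item[i.] In a continuous isometric action of $\hat G(\RR^N)$ on a UMD space, a point
fixed by $G(\RR^N)$ is fixed by $\hat G(\RR^N)$.
\item[ii.] Theorem \ref{main} holds with $\hat G$ in place of $G$. In particular,
$\hat G$ has property (T).
\end{itemize}
\end{theorem}

\begin{proof}
Let $v$ be fixed by $G(\RR^N)$, and write $x=(x_1,x')$. By Lemma \ref{lie}, it suffices
to show that $v$ is fixed by $\exp(\alpha\beta Z)$ whenever $\alpha(x_1)$ and
$\beta(x')$ are test functions with $|\alpha|\leq1$ and $|\partial_2\beta|<1$.

Let $I$ be a bounded open interval containing $\supp\alpha$. Let
$\eta\in C_c^\infty(\RR^N)$ equal $x_2$ on $\bar I\times\supp\beta$. For any
$\mu\in C_c^\infty(I)$ with $|\mu|\leq1$, the map $h$ which adds $\mu(x_1)\beta(x')$ to
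the coordinate $x_2$ belongs to $G(\RR^N)$. It satisfies $\eta\circ h-\eta=\mu\beta$,
so that
\[
\exp(t\mu\beta Z)=h^{-1}\exp(t\eta Z)\,h\,\exp(-t\eta Z).
\]
Since $h$ fixes $v$, we obtain a bound which is independent of $\mu$:
\begin{equation}\label{unif}
\|\exp(t\mu\beta Z)v-v\|\leq\eps(t):=2\|\exp(t\eta Z)v-v\|.
\end{equation}

Let $\partial_y$ be admissible on $I$, and let $\tau$ be a corresponding shear in the
direction $x_1$, with coefficient one on $\supp\beta$. For a positive integer $n$, put
\[
O_k=\{\exp(\mu\beta Z/n)v:\ \mu\in C_c^\infty(I),\ |\mu|\leq1,\
\supp\mu\subset\{y>k\}\}.
\]
These sets contain $v$, are bounded by (\ref{unif}), and satisfy
$\tau O_k=O_{k+1}\subset O_k$. For large $k$, $\exp(\alpha\beta Z/n)$ maps $O_k$ into
$O_{-k}$. By Lemma \ref{nested} it fixes their common centre $c_n$, and hence so does
its $n$th power $\exp(\alpha\beta Z)$. By (\ref{unif}), $\|c_n-v\|\leq\eps(1/n)$, which
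tends to zero. This proves i.

Trivialize $P$ over the charts used in the proof of Theorem \ref{main}. Each ball $U_i$
is diffeomorphic to $\RR^N$, so by i the groups $G(U_i)$ and $\hat G(U_i)$ have the same
fixed points. Thus $\hat G(U_i)$ satisfies (\ref{rigid}), and the rest of that proof
applies without change.
\end{proof}

Apply i to the GNS representation of a state. It follows that, for $N\geq2$, the
constant $1$ is the only normalized, continuous, positive definite function on the
identity component of $C_c^\infty(\RR^N,K)$ which is invariant under $G(\RR^N)$. This is
false for $N=1$; a counterexample with $K=\RR$ is $f\mapsto\exp(-\int|f'|\,dx)$.

\section{Fock Representations}

We now return to the question raised in the introduction.

\begin{theorem}\label{fock}
Let $N\geq2$ and $1<p<\infty$. Let $\pi$ be any unitary representation of $G$,
continuous or not. Let $\Pi$ be an orthogonal projection such that
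\begin{equation}
\pi(g)\Pi\pi(g)^{-1}-\Pi\in\Sch_p,\qquad g\in G.
\end{equation}
Then there is an orthogonal projection $\Pi'$ which commutes with $\pi(G)$ and
satisfies $\Pi'-\Pi\in\Sch_p$.
\end{theorem}

\begin{proof}
$G$ acts isometrically by conjugation on the affine space of self-adjoint operators in
$\Pi+\Sch_p$. By Theorem \ref{abstract} there is a fixed point $F$, and
$F^2-F\in\Sch_p$. Let $\Pi'$ be the spectral projection of $F$ for $[1/2,\infty)$. It
commutes with $\pi(G)$, and $|F-\Pi'|\leq2|F^2-F|$ by the functional calculus. Hence
$\Pi'-\Pi\in\Sch_p$.
\end{proof}

For $p=2$, the fermionic Fock representations defined by $\Pi$ and $\Pi'$ are
equivalent \cite[Chap.~10]{PS86}. The operators which implement $G$ therefore agree, up
to phases, with the ordinary second quantization of $\pi$ relative to $\Pi'$. There is
an invariant vacuum, and no extension. For $p>2$, the theorem rules out the
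polarizations of Mickelsson and Rajeev as well.

A second source of Fock representations is Araki's construction \cite{Ara70}, in which
an affine isometric action on the one-particle space is implemented on the bosonic Fock
space. By Theorem \ref{abstract}, every such representation of $G$ has an invariant
coherent state, up to phases. By Theorem \ref{gauge}, the same holds for continuous
actions of $\hat G$. In particular, the action $A\mapsto gAg^{-1}+dg\,g^{-1}$ on square
integrable connections, which underlies the energy representation and has unbounded
orbits, does not extend to a continuous isometric action of $\hat G$.

Finally, we recall why Theorems \ref{main}, \ref{abstract} and \ref{fock} fail for
$N=1$. Let $\pi$ be the representation of $G(S^1)$ on half-densities, and let $\Pi$ be
the projection onto the modes $e^{inx}$ with $n\geq0$. The operator
$\pi(g)\Pi\pi(g)^{-1}-\Pi$ has a smooth kernel, which depends continuously on $g$
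\cite[Sect.~6.8]{PS86}. Thus $G(S^1)$ acts continuously on $\Pi+\Sch_2$. A fixed point
commutes with rotations, so it is diagonal. It also commutes with the Lie derivative
along $e^{ix}\partial_x$, which maps $e^{inx}$ to $i(n+\frac12)e^{i(n+1)x}$, so it is a
scalar. But no scalar differs from $\Pi$ by a compact operator. Hence there is no fixed
point. By Delorme's theorem \cite[Sect.~2.12]{BHV08}, property (T) would provide one, so
$G(S^1)$ does not have property (T).

\section{Discussion}

Among closed connected manifolds of positive dimension, the circle is the only one whose
diffeomorphism group fails to have property (T). This accounts for its special position
in Fock space quantization. The obstruction is local: by Lemma \ref{local}, it is
already present for diffeomorphisms supported in a bounded part of $\RR^N$. One
coordinate is needed to shear along, and a second one to carry the coefficient of the
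shear, which is why it first appears at $N=2$.

There is no conflict with the Fock modules of \cite{Lar00}. Those are modules of a
non-central extension, and diffeomorphisms act non-linearly on the trajectories being
quantized. Theorem \ref{fock} shows that no choice of unitary one-particle
representation could have replaced this construction by a linear fermionic one.

Our results concern isometric actions. They do not cover non-unitary one-particle
representations, nor general bosonic Bogoliubov transformations. We also do not know
whether Theorem \ref{main} holds for all uniformly convex spaces. Beyond uniform
convexity, the UMD property was used only through Mikhlin's theorem in Lemma
\ref{plane}.

\end{document}
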